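\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newcommand{\dc}{i\partial\overline{\partial}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rm}{\operatorname{Rm}}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\title{H\"older continuous and unbounded potentials in nef classes on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study Ricci-flat potentials on K3 surfaces as the K\"ahler class tends to a nef class of volume zero. On almost every surface, almost every such class contains a unique closed positive current, and its potential is H\"older continuous with an exponent independent of the surface. On a Baire generic surface, almost every such class contains no closed positive current with bounded potential. This disproves a conjecture of Tosatti, also for projective surfaces.
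\end{abstract}

\section{Introduction}
When a K\"ahler class approaches the boundary of the K\"ahler cone, the associated Monge-Amp\`ere equation degenerates, and one asks how much regularity survives. Dinew \cite{Di} named this limiting case as one of two analytic problems raised by the K\"ahler-Ricci flow, the other being the equation on singular varieties. His own theorem concerns the interior of the cone. For densities in $L^p$, $p>1$, Ko\l odziej \cite{Ko} had proved H\"older continuity, and \cite{Di} shows that the exponent does not depend on the manifold if the orthogonal bisectional curvature is non-negative.

Much has been settled since. The curvature assumption was removed in \cite{DDGHKZ}, and the supremum of the admissible exponents in dimension $n$ is now known to be $2(p-1)/np$ (see \cite{Opt}). On normal K\"ahler spaces the potentials are bounded and continuous (\cite{EGZ1}, \cite{CC}); for their metric geometry see \cite{GSS1}, \cite{GSS2}. For limits of volume zero there is a uniform bound if the limiting class has a smooth semipositive representative (\cite{EGZ2}, \cite{DP}). Here we consider the first case in which such a representative may fail to exist, namely Ricci-flat metrics on a K3 surface.

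Let $X$ be a K3 surface with a Ricci-flat K\"ahler form $\om$, whose class $\ka$ satisfies $\ka^2=1$. The set
$$\mathcal S=\{\alpha\in H^{1,1}(X,\R):\ \alpha^2=0,\ \alpha\cdot\ka=1\}$$
is a round sphere of dimension $18$. Let $\theta$ be the harmonic representative of $\alpha\in\mathcal S$. If $\alpha$ is nef, Yau's theorem \cite{Y} gives for every $t>0$ a unique smooth solution of
\begin{equation}\label{MA}
(\theta+t\om+\dc\varphi_t)^2=(2t+t^2)\,\om^2,\quad \theta+t\om+\dc\varphi_t>0,\quad \int_X\varphi_t\,\om^2=0.
\end{equation}
We are interested in the limit $t\to0$. The following was known.

\begin{theorem}\label{known}
A nef class $\alpha$ on a K3 surface $X$ contains a closed positive current with
\begin{enumerate}
\item smooth potential, if $\alpha^2>0$ or $\alpha$ is rational \textup{(\cite{FT1})};
\item H\"older continuous potential, if $\alpha$ is the expanded eigenclass of an automorphism of positive entropy \textup{(\cite{Ca}, \cite{DS})};
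\item continuous potential, if $X$ is projective of Picard number at least $3$, has no $(-2)$-curves, and $\alpha$ is the class of an $\R$-divisor \textup{(\cite{FT2})}.
\end{enumerate}
\end{theorem}

H\"older continuity also holds for the limit currents of random products of automorphisms \cite{CD}. In general a smooth semipositive representative does not exist \cite{FT1}, but the following has been expected, on all Calabi-Yau manifolds.

\begin{conjecture}[Tosatti, see \cite{T2}, \cite{T3}]\label{con}
Every nef class contains a closed positive current with bounded, and even continuous, potential. The solutions of \eqref{MA} stay uniformly bounded as $t\to0$.
\end{conjecture}

The results above for classes of volume zero use fibrations or automorphisms, and a very general K3 surface has neither. We show that there the answer depends on whether ``general'' refers to measure or to category.

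Let $(X_b)_{b\in B}$ be the Kuranishi family of a K3 surface, or the subfamily on which a given ample class $h$ stays of type $(1,1)$. Thus $B$ is a small ball of complex dimension $20$ or $19$. Fix a smooth family of forms $\om_b$ as above, with spheres $\mathcal S_b$. For $b$ outside countably many hypersurfaces all classes in $\mathcal S_b$ are nef.

\begin{theorem}\label{main}
{\rm (a)} Let $R:(0,1]\to[1,\infty)$ be any continuous function. For $b$ in a dense $G_\delta$ subset of $B$, almost every $\alpha\in\mathcal S_b$ is nef and has the following properties. No closed positive current in $\alpha$ has a bounded potential, or even a potential in $W^{1,2}$, and
$$\limsup_{t\to0}\|\varphi_t\|_\infty/R(t)=\infty.$$

{\rm (b)} There is an absolute constant $\gamma>0$ such that for almost every $b\in B$, almost every $\alpha\in\mathcal S_b$ is nef and contains exactly one closed positive current $\theta+\dc\varphi$. With the normalization $\int\varphi\,\om_b^2=0$ we have $\varphi\in C^\gamma(X_b)$, and $\varphi_t\to\varphi$ in $C^\gamma(X_b)$.
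\end{theorem}

Part (a) disproves Conjecture \ref{con}, for instance on quartic surfaces, and shows that no rate of growth can replace the conjectured bound. Products with abelian varieties give projective counterexamples in every dimension $n\geq2$. Part (b) is a counterpart of the theorem of \cite{Di} in the limiting case: for almost all data the potential is H\"older continuous, and the exponent does not depend on the manifold.

The two behaviours are governed by small divisors. Put $\Lambda=H^2(X,\mathbb Z)$ and call $\delta\in\Lambda$ a {\it root} if $\delta^2=-2$. Let $\Om$ be the class of a holomorphic $2$-form with $\Om\cdot\overline\Om=2$. First we give a necessary condition.

\begin{theorem}\label{nec}
Suppose that $\alpha$ contains a closed positive current with bounded potential. Then there is a constant $C_1$ such that every root with $\delta\cdot\ka>0$ and $|\delta\cdot\Om|<1/2$ satisfies
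\begin{equation}\label{neceq}
-\delta\cdot\alpha\leq C_1\,\frac{\delta\cdot\ka}{\log(1/|\delta\cdot\Om|)}.
\end{equation}
If the potential is H\"older continuous, then $-\delta\cdot\alpha\leq C_1(\delta\cdot\ka)|\delta\cdot\Om|^{a}$ for some $a>0$.
\end{theorem}

For a sufficient condition, let $W\subset\Lambda_\R$ be a positive definite $3$-plane, let $v^+$ be the orthogonal projection of $v$ to $W$, and put $|v^+|=\sqrt{v^+\cdot v^+}$. Define the {\it height}
$$H(W)=\sup\big\{1,\ |f^+|^{-12},\ |\delta^+|^{-1}:\ f\in\Lambda\setminus\{0\},\ f^2=0,\ \delta\text{ a root}\big\}.$$
For $\alpha\in\mathcal S$ and $s\geq0$ put
\begin{equation}\label{ray}
\ka_s=e^{-s}\ka+(\sinh s)\,\alpha,\qquad W_s=\operatorname{span}(\operatorname{Re}\Om,\operatorname{Im}\Om,\ka_s),\qquad H_s=H(W_s).
\end{equation}
Then $\ka_s^2=1$, and with respect to $W_s$ we have $|v^+|^2=|v\cdot\Om|^2+(v\cdot\ka_s)^2$.

\begin{theorem}\label{suf}
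Let $\alpha\in\mathcal S$ be nef.

{\rm (a)} If $\int_0^\infty e^{-s}H_s\,ds<\infty$, then $\varphi_t$ converges uniformly to a function $\varphi$, and $\theta+\dc\varphi$ is the only closed positive current in $\alpha$.

{\rm (b)} If $A=\limsup_{S\to\infty}\frac1S\int_0^SH_s\,ds<\infty$, then the convergence holds in $C^{c/A}(X)$, where $c>0$ is an absolute constant.
\end{theorem}

A root whose wall $\delta^\perp$ is crossed by $\ka_s$ at time $s_\delta$, with speed of order one, contributes about $e^{-s_\delta}\log(1/|\delta\cdot\Om|)$ to the integral in (a). So this is a condition of Brjuno type. Theorems \ref{nec} and \ref{suf} do not add up to an exact criterion. We do not know whether on almost every K3 surface {\it every} nef class has a bounded potential. Our counterexamples are not classes of $\R$-divisors.

Several ideas come from earlier work. Following a geodesic ray towards $\alpha$ and summing the changes of potential is the method of Filip and Tosatti \cite{FT2}, who work with the automorphism group of one surface. Sibony, Soldatenkov and Verbitsky \cite{SSV} used ergodic theory on the period space, together with diameter bounds, to prove uniqueness of the current for generic classes; so the new part of Theorem \ref{main}(b) is the regularity. The category argument is modelled on Cremer's examples of non-linearizable germs. Our main new tool is Proposition \ref{est}, which bounds the geometry of a Ricci-flat K3 surface by the height of its period. It relies on the description of collapsed limits by Sun and Zhang \cite{SZ}.

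{\bf Notation.} The letters $C,c$ stand for positive absolute constants. Constants written $C_1$ may depend on $X$, $\om$, $\alpha$ and the potential under consideration. All of them may change from line to line. A Ricci-flat K\"ahler form is {\it normalized} if $\mu=\om^2$ is a probability measure. We then write $D$ for the diameter and $\Delta u=\dc u\wedge\om/\mu$, which is a fixed multiple of the Riemannian Laplacian.

\section{Preliminaries}
We use the following standard facts (see \cite{Hu} and \cite[Chapter 12]{Be}). The lattice $\Lambda$ is even and unimodular, of signature $(3,19)$.

(K1) If a root $\delta$ has type $(1,1)$, then $\delta$ or $-\delta$ is effective. If there is no such root, the K\"ahler cone is a component of $\{v\in H^{1,1}(X,\R):v^2>0\}$.

(K2) The period map identifies $B$ with an open set of oriented positive planes in $\Lambda_\R$, or in $h^\perp$. The rational planes are dense. They correspond to surfaces of Picard number $20$, and each of these has a root of type $(1,1)$.

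(K3) A normalized Ricci-flat metric is hyperk\"ahler. Its {\it period} is the positive $3$-plane $W=\operatorname{span}(\operatorname{Re}\Om,\operatorname{Im}\Om,\ka)$. Every unit vector of $W$ is the K\"ahler class of a parallel complex structure, whose period plane is the orthogonal complement of this vector in $W$. The periods that occur are exactly the $3$-planes orthogonal to no root. The $O(\Lambda)$-orbit of $W$ determines the metric up to isometry, and the diameter $D(W)$ is continuous in $W$.

All normalized Ricci-flat forms on a given complex surface have the same volume form $\mu$. Bishop's inequality gives $D\geq c$. The estimates of Li and Yau (see \cite{SY}) bound the first eigenvalue below by $cD^{-2}$ and give a Gaussian upper bound for the heat kernel. Hence the Green function, defined by
$$u(x)-\int u\,\mu=-\int G(x,\cdot)\,\Delta u\ \mu,\qquad \int G(x,\cdot)\,\mu=0,$$
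satisfies
\begin{equation}\label{green}
-CD^2\leq G(x,y)\leq CD^2+C\int_0^{D^2}\frac{e^{-d(x,y)^2/5\tau}}{\mu(B(x,\sqrt\tau))}\,d\tau.
\end{equation}
In particular
\begin{equation}\label{sup}
u\leq CD^2\quad\text{if $u$ is $\om$-psh and }\int u\,\mu=0.
\end{equation}

By the Gauss-Bonnet formula, $\int|\Rm|^2d\vol$ takes the same value for all Ricci-flat K3 metrics. So the local structure theorems of \cite[Sections 3--5]{SZ}, which build on \cite{CT}, apply to them and give the following.

\begin{theorem}[Sun-Zhang]\label{SZ}
Let $(X_j,g_j,x_j)$ be pointed hyperk\"ahler K3 surfaces of diameter at least $1$, with $\vol B(x_j,1)\to0$. Let $(Z,z,\nu)$ be a pointed measured Gromov-Hausdorff limit, the measures being scaled so that $B(x_j,1)$ has mass one. Then $Z$ is smooth outside a finite set, and one of the following holds.
\begin{enumerate}
\item $Z$ is a three-dimensional Riemannian orbifold, and $\nu$ has a smooth positive density.
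\item $Z$ is a surface with a special K\"ahler metric, hence of non-negative curvature, whose tangent cones are flat two-dimensional cones. The measure $\nu$ is a multiple of the area.
\item $Z$ is one-dimensional. On each smooth interval the metric is $L\,dy^2$ and $\nu$ is a multiple of $L\,dy$, where $L$ is a positive affine function of a coordinate $y$.
\end{enumerate}
\end{theorem}

We shall use only one consequence. For small $r$, the measure $\nu(B(z,r))$ is bounded below by a positive multiple of $r^3$, $r^2$ and $r^{4/3}$ in the three cases. Thus
\begin{equation}\label{cubic}
\liminf_{r\to0}r^{-3}\nu(B(z,r))>0.
\end{equation}

Finally we recall the regularization used in \cite{Di}. For a bounded $\theta$-psh function $u$, let $u_r$ be its average at scale $r$, taken with a smooth kernel by means of the holomorphic part of the exponential map. Then $|\dc u_r|\leq C_1r^{-2}$.

\begin{theorem}[Demailly {\cite[Section 4]{De}}, see also {\cite[Section 1]{BD}}]\label{reg}
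There is a constant $K$ such that, for small $r$, the function $u_r+Kr^2$ is increasing and convex in $\log r$, and
$$\theta+\dc u_r\geq-K(\lambda_r+r)\,\om,\qquad \lambda_r=\frac{\partial(u_r+Kr^2)}{\partial\log r}.$$
\end{theorem}

Under the curvature assumption of \cite{Di} the term $\lambda_r$ can be omitted. On a K3 surface we have to keep it, and it produces the logarithm in \eqref{neceq}.

\section{Proofs}
{\bf Unbounded potentials.} We begin with Theorem \ref{main}(a). The idea is that a bound on the potentials passes to limits in $B$, while on a dense set of surfaces almost no class is nef.

Regard the $X_b$ as one smooth manifold with a smoothly varying complex structure. Identify the spheres $\mathcal S_b$ isometrically with $S^{18}$, smoothly in $b$. The harmonic form $\theta$ depends smoothly on $(b,\alpha)\in B\times S^{18}$. For an integer $M$ we define two sets of pairs $(b,\alpha)$:
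\begin{itemize}
\item $(b,\alpha)\in F_M$ if for every $t\in(0,1]$ there is a $(\theta+t\om_b)$-psh function $u$ with $|u|\leq MR(t)$;
\item $(b,\alpha)\in F'_M$ if there is a $\theta$-psh function $u$ with $\|u\|_{W^{1,2}}\leq M$, the norm being taken in a fixed Riemannian metric.
\end{itemize}

\begin{lemma}\label{closed}
The sets $F_M$ and $F'_M$ are closed. If $(b,\alpha)$ belongs to one of them, then $\alpha\cdot E\geq0$ for every curve $E\subset X_b$.
\end{lemma}
\begin{proof}
Let $(b_j,\alpha_j)\in F_M$ converge to $(b,\alpha)$. Fix $t$ and let $u$ be a weak-$*$ limit in $L^\infty$ of the corresponding functions $u_j$. Let $\eta$ be a smooth strictly positive $(1,1)$-form on $X_b$. Its $(1,1)$-parts $\eta_j$ on $X_{b_j}$ are positive for large $j$ and tend smoothly to $\eta$. Therefore
$$\int(\theta+t\om_b)\wedge\eta+u\,\dc\eta=\lim_j\int(\theta_j+t\om_{b_j})\wedge\eta_j+u_j\,i\partial_j\overline\partial_j\eta_j\geq0.$$
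So $u$ agrees almost everywhere with a $(\theta+t\om_b)$-psh function, and $|u|\leq MR(t)$. The same argument with weak limits in $W^{1,2}$ applies to $F'_M$.

Let $E$ be an irreducible curve. If $(b,\alpha)\in F_M$, restriction of the bounded potentials to $E$ gives $(\alpha+t\ka)\cdot E\geq0$ for all $t\in(0,1]$. If $(b,\alpha)\in F_M'$, the trace measure of $T=\theta+\dc u$ lies in $W^{-1,2}$. It therefore does not charge $E$, which has capacity zero. Thus the generic Lelong number of $T$ along $E$ vanishes. Demailly's approximation theorem \cite{De92} gives currents $T_k\geq-\om_b/k$ in $\alpha$, with analytic singularities, whose potentials are not identically $-\infty$ on $E$. Restricting them to $E$ we get $\alpha\cdot E\geq0$.
\end{proof}

\begin{lemma}\label{null}
If $X$ has Picard number $20$, then for almost every $\alpha\in\mathcal S$ there is an effective root $\delta$ with $\delta\cdot\alpha<0$.
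\end{lemma}
\begin{proof}
The classes of square one in $H^{1,1}(X,\R)$ with positive degree form a hyperbolic space $\mathbb H^{19}$, in which $\ka_s$ is the geodesic ray from $\ka$ to $\alpha$. The isometries of the N\'eron-Severi lattice act on $\mathbb H^{19}$ with finite covolume. They preserve the family of walls $\delta^\perp$, where $\delta$ is a root of type $(1,1)$, and this family is non-empty by (K2).

The geodesic flow of the quotient is ergodic \cite{Mo}, so almost every forward orbit is dense. Density of a forward orbit depends only on its endpoint at infinity. Hence for almost every $\alpha$ the ray $\ka_s$ has dense image in the unit tangent bundle of the quotient, and so it crosses a wall $\delta^\perp$ at some time $s>0$. By (K1) we may take $\delta$ effective. Then $\delta\cdot\ka>0$ and $\delta\cdot\ka_s=0$, so \eqref{ray} gives $\delta\cdot\alpha<0$.
\end{proof}

Let $F$ be one of the sets $F_M$, $F'_M$, and let $m_F(b)$ be the measure of its slice over $b$. Since $F$ is closed, $m_F$ is upper semicontinuous by Fatou's lemma. By the two lemmas and (K2) it vanishes on a dense subset of $B$. So each set $\{m_F<1/k\}$ is open and dense.

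Intersect these countably many sets, and remove the hypersurfaces on which some root has type $(1,1)$. By Baire's theorem we obtain a dense $G_\delta$ set. For $b$ in it, every $\alpha\in\mathcal S_b$ is nef by (K1), and almost every $\alpha$ lies in none of the sets $F_M$, $F'_M$. Such a class has no potential in $W^{1,2}$. It has no bounded potential either, since a bounded $\theta$-psh function would put it in some $F_M$. Finally $\sup_{0<t\leq1}\|\varphi_t\|_\infty/R(t)=\infty$, and the quotient is bounded on every interval $[t_0,1]$. This proves Theorem \ref{main}(a).

\medskip
{\bf The arithmetic obstruction.} We prove Theorem \ref{nec}. Let $u$ be a bounded $\theta$-psh function and put $\eta_r=\theta+\dc u_r$. By the convexity in Theorem \ref{reg}, we have $\lambda_r\leq C_1/|\log r|$. If $u\in C^{a'}$ with $0<a'\leq1$, convexity also gives
$$\lambda_r\leq u_{er}-u_r+C_1r^2\leq C_1r^{a'}.$$
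Thus $\eta_r\geq-C_1\ell(r)\om$ and $|\eta_r|\leq C_1r^{-2}$, where $\ell(r)=1/|\log r|$ or $\ell(r)=r^{a'}$ respectively.

Let $\delta$ be a root as in the theorem and put $\epsilon=|\delta\cdot\Om|$. Only finitely many of these roots have $\delta\cdot\ka\leq1$, so $\delta\cdot\ka\geq1/C_1$. Let $J$ be the complex structure of $X$, and let $J'$ be the parallel complex structure whose K\"ahler class is $\delta^+/|\delta^+|$. Then $|J'-J|\leq C_1\epsilon$ at every point.

The root $\delta$ has type $(1,1)$ and positive degree for $J'$. By (K1) it is represented by an effective $J'$-holomorphic curve $E$, of area $|\delta^+|\leq C_1\,\delta\cdot\ka$. For a unit vector $v$ tangent to $E$,
$$\eta_r(v,J'v)\geq\eta_r(v,Jv)-C_1\epsilon r^{-2}\geq-C_1\big(\ell(r)+\epsilon r^{-2}\big).$$
The form $\eta_r$ is closed and represents $\alpha$. Integrating it over $E$ we get
$$-\delta\cdot\alpha\leq C_1\big(\ell(r)+\epsilon r^{-2}\big)\,\delta\cdot\ka.$$
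Take $r$ to be a small fixed multiple of $\epsilon^{1/3}$, or let $r\to0$ if $\epsilon=0$. This gives both assertions.

\begin{remark}
The pairs $(b,\alpha)$ satisfying \eqref{neceq} with a given constant form a closed set. By Lemma \ref{null}, its slices over the surfaces of Picard number $20$ have measure zero. Hence, after shrinking the $G_\delta$ set, the condition \eqref{neceq} itself fails for almost every class in Theorem \ref{main}(a).
\end{remark}

{\bf Geometry in terms of the height.} We now consider an arbitrary normalized Ricci-flat K3 metric, with period $W$ and height $H=H(W)$. The first step of the next proof is a quantitative form of the diameter estimate in \cite{T1}.

\begin{lemma}\label{diam}
We have $D^8\leq CH$.
\end{lemma}
\begin{proof}
Let $\om,\om'$ be normalized Ricci-flat forms on the same complex surface, with classes $\ka,\ka'$ and diameters $D,D'$. Let $x,y$ realize $D'$ and put $\rho=d_{\om'}(x,\cdot)$. By the Bishop-Gromov inequality, the $\om'$-balls of radius $D'/4$ about $x$ and $y$ have measure at least $4^{-4}$. So the variance of $\rho$ with respect to $\mu$ is at least $cD'^2$. On the other hand $|\nabla\rho|^2_\om\leq\operatorname{tr}_\om\om'$, and the Poincar\'e inequality for $\om$ yields
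\begin{equation}\label{move}
D'^2\leq CD^2\int\operatorname{tr}_\om\om'\ \mu=2C\,(\ka\cdot\ka')\,D^2.
\end{equation}

Fix a period $W_*$. The singular value decomposition shows that every positive $3$-plane $W'$ has an orthonormal basis
$$e_i'=(\cosh t_i)\,e_i+(\sinh t_i)\,n_i,\qquad i=1,2,3,$$
where $(e_i)$ is an orthonormal basis of $W_*$ and the $n_i\in W_*^\perp$ are mutually orthogonal of square $-1$. For a dense set of parameters $(e_i,n_i,t_i)$, no root is orthogonal to $e_3$ or to $e_1'$. Indeed, no root is orthogonal to $W_*$, so each root excludes only a nowhere dense analytic subset.

For such parameters we replace $e_1,e_2,e_3$ by $e_1',e_2',e_3'$, one at a time. The period planes kept fixed in the three steps are $\langle e_2,e_3\rangle$, $\langle e_1',e_3\rangle$ and $\langle e_1',e_2'\rangle$. None is orthogonal to a root, so by (K1) and (K3) each step changes only the K\"ahler class of a complex surface. Three applications of \eqref{move} give
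\begin{equation}\label{three}
D(W')^2\leq C\cosh t_1\cosh t_2\cosh t_3.
\end{equation}
By continuity this holds for every period $W'$.

It remains to choose a good representative of the orbit $O(\Lambda)W$. Let $p_i,q_i$, $i=1,2,3$, be standard isotropic bases of three mutually orthogonal hyperbolic planes in $\Lambda$. Let $a(\tau)$ multiply $p_i$ by $e^{\tau_i}$ and $q_i$ by $e^{-\tau_i}$, and fix their orthogonal complement. Put $W_\circ=\operatorname{span}(p_i+q_i)$. By reduction theory \cite{Bo},
$$W=g\,k\,n\,a(\tau)W_\circ.$$
Here $g\in O(\Lambda)$, $k$ belongs to a fixed finite subset of $O(\Lambda_{\mathbb Q})$, $n$ belongs to a fixed compact set of isometries with $np_1=\pm p_1$, and $\tau_1-\tau_2$, $\tau_2-\tau_3$, $\tau_3$ are all at least $-C$.

A bounded multiple $f$ of $gkp_1$ is an isotropic vector of $\Lambda$, and $|f^+|\leq Ce^{-\tau_1}$ with respect to $W$. Thus $e^{12\tau_1}\leq CH$. The operator norm of $kna(\tau)$ is at most $Ce^{\tau_1}$, so for $W'=g^{-1}W$ we have $\cosh t_i\leq Ce^{\tau_1}$. Now \eqref{three} gives $D^8\leq Ce^{12\tau_1}\leq CH$.
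\end{proof}

The next lemma says that collapsed balls lose volume more slowly than Euclidean ones when they shrink.

\begin{lemma}\label{volume}
For all $x$ and $0<r\leq D$ we have $\mu(B(x,r))\geq c\min\{r^4,(r/D)^{16/5}\}$.
\end{lemma}
\begin{proof}
We claim that there is an absolute constant $\epsilon>0$ with the following property. If $r\leq D$ and $\vol B(x,r)<\epsilon r^4$, then
$$\vol B(x,\vartheta r)\geq\vartheta^{16/5}\vol B(x,r)\quad\text{for some }\vartheta\in[\epsilon,1/2].$$
Otherwise take counterexamples for $\epsilon=1/j$, rescale them so that $r=1$, and pass to a limit as in Theorem \ref{SZ}. It satisfies $\nu(B(z,\vartheta))\leq\vartheta^{16/5}$ for all $\vartheta\leq1/2$, which contradicts \eqref{cubic}.

Start from $r_0=D$ and apply the claim as long as possible. This produces radii with $\epsilon r_k\leq r_{k+1}\leq r_k/2$ and $\mu(B(x,r_k))\geq(r_k/D)^{16/5}$. For $r_{k+1}\leq r\leq r_k$ we get $\mu(B(x,r))\geq(\epsilon r/D)^{16/5}$. If the process stops at $r_k$, the Bishop-Gromov inequality gives $\vol B(x,r)\geq\epsilon r^4$ for all $r\leq r_k$.
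\end{proof}

A primitive real $(1,1)$-form $\beta$ has eigenvalues $\pm|\beta|$ with respect to $\om$; we take this as the definition of $|\beta|$. Then $\beta\wedge\beta=-|\beta|^2\mu$. If $\beta$ is closed, it is harmonic, being anti-self-dual.

\begin{proposition}\label{est}
Let $\beta$ be a closed primitive real $(1,1)$-form with $\int|\beta|^2\mu=1$. Let $\psi$ solve $\Delta\psi=|\beta|^2-1$ with $\int\psi\,\mu=0$. Then
$$\sup|\Rm|+\sup|\beta|+\sup|\psi|\leq CH.$$
\end{proposition}
\begin{proof}
The minimum in Lemma \ref{volume} equals $r^4$ when $r\leq D^{-4}$. So Lemma \ref{diam} gives
\begin{equation}\label{nc}
\vol B(x,r)\geq cr^4\quad\text{for } r\leq cH^{-1/2}.
\end{equation}

Suppose that along some sequence of metrics $Q_j=\sup|\Rm|$ satisfies $Q_j/H_j\to\infty$. Multiply the metrics by $Q_j$ and take base points of maximal curvature. By \eqref{nc}, a subsequence converges smoothly to a complete non-flat hyperk\"ahler $4$-manifold with Euclidean volume growth and square integrable curvature. The limit is ALE by \cite{BKN}. By \cite{Kr} it is diffeomorphic to the minimal resolution of a non-trivial Kleinian singularity, so it contains a sphere of self-intersection $-2$.

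Transplanted to the original surfaces, this sphere represents roots $\delta_j$ and has area $O(1/Q_j)$. Wirtinger's inequality gives $|\delta_j^+|=O(1/Q_j)$. Hence $Q_j=O(H_j)$, a contradiction. This proves the bound for the curvature.

Put $\varrho=cH^{-1/2}$ with $c$ small. The Bochner formula for the harmonic form $\beta$ gives $\Delta|\beta|\geq-C\varrho^{-2}|\beta|$ weakly. By the mean value inequality on $B(x,\varrho)$ and \eqref{nc},
$$|\beta|^2(x)\leq C\varrho^{-4}\int|\beta|^2\mu\leq CH^2.$$

Finally insert Lemma \ref{volume} into \eqref{green}. With $d=d(x,y)$, Young's inequality gives
$$|G(x,y)|\leq C\big(d^{-2}+D^{16/5}d^{-6/5}+D^2\big)\leq C\big(d^{-2}+D^8\big).$$
We have $\psi(x)=-\int G(x,\cdot)|\beta|^2\mu$. On $B(x,\varrho)$ we use the pointwise bound for $\beta$ and Bishop's inequality, and outside it the $L^2$ bound. Thus
$$|\psi(x)|\leq C\Big(H^2\int_{B(x,\varrho)}d^{-2}\mu+\varrho^{-2}+D^8\Big)\leq C\big(H^2\varrho^2+H\big)\leq CH.$$
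\end{proof}

{\bf A formula for the potentials.} We turn to Theorem \ref{suf}. Since $\alpha$ is nef, every $\ka_s$ is a K\"ahler class. Let $\om_s\in\ka_s$ be the Ricci-flat form. It is normalized, has period $W_s$, and depends smoothly on $s$. We differentiate it twice; such variations were studied in \cite{Wi}.

Put $\beta_s=\dot\om_s$. Differentiating $\om_s^2=\mu$ gives
$$\beta_s\wedge\om_s=0,\qquad \ddot\om_s\wedge\om_s=-\beta_s\wedge\beta_s=|\beta_s|^2\mu.$$
So $\beta_s$ is closed and primitive, and $\int|\beta_s|^2\mu=-\dot\ka_s^2=1$. As $\ddot\ka_s=\ka_s$, we can write $\ddot\om_s=\om_s+\dc\psi_s$ with $\int\psi_s\,\mu=0$. Then $\Delta_{\om_s}\psi_s=|\beta_s|^2-1$, and Proposition \ref{est} shows that
\begin{equation}\label{bounds}
-CH_s\,\om_s\leq\dot\om_s\leq CH_s\,\om_s,\qquad\|\psi_s\|_\infty\leq CH_s.
\end{equation}

Solving the linear equation $\ddot\om_s-\om_s=\dc\psi_s$ we obtain
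$$\om_s=(\cosh s)\,\om+(\sinh s)\,\beta_0+\dc\int_0^s\sinh(s-\tau)\,\psi_\tau\,d\tau.$$
Note that $\om+\beta_0=\theta$. From now on $t$ and $s$ are related by $t=e^{-s}/\sinh s=\coth s-1$. Then $\om_s/\sinh s$ is the Ricci-flat form in $\alpha+t\ka$, and comparison with \eqref{MA} gives
\begin{equation}\label{formula}
\varphi_t=\int_0^s\big(e^{-\tau}-t\sinh\tau\big)\,\psi_\tau\,d\tau.
\end{equation}
The kernel lies between $0$ and $e^{-\tau}$.

Assume that $\int_0^\infty e^{-s}H_s\,ds<\infty$. By \eqref{bounds}, \eqref{formula} and dominated convergence, $\varphi_t$ tends uniformly to
$$\varphi=\int_0^\infty e^{-\tau}\psi_\tau\,d\tau,$$
and $\theta+\dc\varphi\geq0$. Let $v$ be another $\theta$-psh function with $\int v\,\mu=0$. The function $(\sinh s)(v-\varphi_t)$ is $\om_s$-psh and has mean zero. By \eqref{sup} and Lemma \ref{diam},
$$v-\varphi_t\leq CH_s/\sinh s.$$
The right hand side tends to zero along a sequence $s\to\infty$. Hence $v\leq\varphi$, and the two functions are equal since their integrals agree. This proves part (a).

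Under the assumption of (b) we have $A\geq1$ and $\int_0^sH_\tau\,d\tau\leq2As+C_1$, so part (a) applies. Let $t\leq1$. Formula \eqref{formula} gives
\begin{equation}\label{rate}
\|\varphi_t-\varphi\|_\infty\leq C\int_s^\infty e^{-\tau}H_\tau\,d\tau+Ce^{-s}\int_0^sH_\tau\,d\tau\leq C_1e^{-s/2}.
\end{equation}
Integrating the first inequality in \eqref{bounds} we get $\om_s\leq C_1e^{Ls}\om$, where $L=CA$. Therefore $|\Delta_\om\varphi_t|\leq C_1e^{Ls}$, and the linear elliptic estimate on the fixed manifold $(X,\om)$ yields
\begin{equation}\label{grad}
\|\nabla\varphi_t\|_\infty\leq C_1e^{Ls}.
\end{equation}

Given two nearby points $x,y$, define $\sigma$ by $d_\om(x,y)=e^{-(L+1/2)\sigma}$. If $s\leq\sigma$, apply \eqref{grad} directly. If $s>\sigma$, use \eqref{rate} to replace $\varphi_t$ by the potential at time $\sigma$, and apply \eqref{grad} to the latter. In both cases
$$|\varphi_t(x)-\varphi_t(y)|\leq C_1e^{-\sigma/2}=C_1\,d_\om(x,y)^{1/(2L+1)}.$$
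Together with \eqref{rate} this gives convergence in every H\"older space of smaller exponent. Theorem \ref{suf} is proved.

\medskip
{\bf Almost every class.} To obtain Theorem \ref{main}(b) we show that, almost everywhere, the number $A$ equals an absolute constant. Let $\mathbf G$ be the identity component of $O(\Lambda_\R)$ and let $\Gamma=\mathbf G\cap O(\Lambda)$. For a fixed positive $3$-plane $W_0$, the function $g\mapsto H(gW_0)$ descends to $\Gamma\backslash\mathbf G$, which has finite volume.

\begin{lemma}\label{int}
The mean value $A_0$ of $H$ on $\Gamma\backslash\mathbf G$ is finite.
\end{lemma}
\begin{proof}
We have
$$H\leq1+\sum_{|f^+|<1}|f^+|^{-12}+\sum_{|\delta^+|<1}|\delta^+|^{-1},$$
where $f$ runs over primitive isotropic vectors and $\delta$ over roots. Each kind of vector forms finitely many $\Gamma$-orbits. The stabilizers in $\mathbf G$ are locally isomorphic to $SO(2,18)\ltimes\R^{20}$ and $SO(3,18)$. They have no non-trivial characters, so their integer points have finite covolume \cite{Bo}.

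By unfolding, the integral of each sum is a finite multiple of the integral of its general term over the quadric $\{v^2=-m\}$, where $m=0$ or $m=2$. In terms of $r=|v^+|$, the invariant measure on this quadric is a multiple of $r^2(r^2+m)^{17/2}dr$. The two integrals are
$$\int_0^1r^{-12}r^{19}\,dr\quad\text{and}\quad\int_0^1r^{-1}r^2(r^2+2)^{17/2}\,dr,$$
and both converge.
\end{proof}

A {\it frame} is an orthogonal system $(e_1,e_2,\ka,\xi)$ in $\Lambda_\R$ with squares $1,1,1,-1$. It defines $\Om=e_1+ie_2$ and $\alpha=\ka+\xi$, and hence $W_s$ and $H_s$ by \eqref{ray}. Call a frame {\it typical} if for some $s_0$
$$\lim_{S\to\infty}\frac1S\int_{s_0}^SH_s\,ds=A_0.$$
The motion $W_0\mapsto W_s$ is induced by a non-compact one-parameter subgroup of $\mathbf G$, which acts ergodically on $\Gamma\backslash\mathbf G$ by Moore's theorem \cite{Mo}. By Lemma \ref{int} and Birkhoff's theorem, almost every frame is typical.

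The frames coming from $B\times S^{18}$ form a set of measure zero, so one more step is needed.

\begin{lemma}\label{stable}
Whether a frame is typical depends only on the ray $\R_{>0}\alpha$ and on the image of the plane $\langle e_1,e_2\rangle$ in $\alpha^\perp/\R\alpha$.
\end{lemma}
\begin{proof}
Take a typical frame and a second, primed, frame with the same data. A shift of $s$ and a change of orthonormal basis in the plane do not affect typicality. So we may assume that $\alpha'=\alpha$ and $e_i'=e_i+c_i\alpha$.

Let $\|v\|_s^2=2|v^+|_s^2-v^2$ be the Euclidean norm associated with $W_s$. It satisfies $|v\cdot w|\leq\|v\|_s\|w\|_s$. We have $\|\alpha\|_s=\sqrt2e^{-s}$, and $\|\cdot\|_s$ is independent of $s$ on $\{\ka,\xi\}^\perp$. Moreover $\ka_s'-\ka_s=e^{-s}(\ka'-\ka)$, where $\ka'-\ka$ lies in $\alpha^\perp=\R\alpha\oplus\{\ka,\xi\}^\perp$. Consequently, uniformly in $v$,
\begin{equation}\label{close}
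\big|\,|v^+|'_s-|v^+|_s\big|=O(e^{-s})\,\|v\|_s.
\end{equation}
For isotropic $v$ this is a relative error $O(e^{-s})$.

For a root we have $\big|\frac d{ds}|\delta^+|_s\big|\leq(2+|\delta^+|_s^2)^{1/2}$. So if $|\delta^+|_s=\epsilon\leq1$, then $|\delta^+|_{s+\tau}\leq\epsilon+C\tau$ for $0\leq\tau\leq1$, and
$$\int_s^{s+1}H_\tau\,d\tau\geq c\log(1/\epsilon).$$
For a typical frame the left hand side is $o(s)$. Hence $|\delta^+|_s\geq e^{-s/2}$ for all roots once $s$ is large, and \eqref{close} is a relative error $O(e^{-s/2})$ for roots as well. Thus $H'_s/H_s\to1$, and the second frame is typical.
\end{proof}

Let $\mathcal Z$ be the manifold of pairs formed by an isotropic ray $\R_{>0}\alpha$ and a positive plane in $\alpha^\perp/\R\alpha$. The space of frames fibres over $\mathcal Z$, so by Lemma \ref{stable} almost every point of $\mathcal Z$ is typical.

The natural map $B\times S^{18}\to\mathcal Z$ is a submersion. For the full Kuranishi family this follows from (K2), since the pairs formed by a positive plane and an isotropic ray orthogonal to it make up a homogeneous space over $\mathcal Z$. For the polarized family, $\alpha\cdot h\neq0$ by the Hodge index theorem. Hence $\alpha^\perp\cap h^\perp\to\alpha^\perp/\R\alpha$ is an isomorphism, and the map is a local diffeomorphism.

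By Fubini's theorem, for almost every $b$ the frame of almost every $\alpha\in\mathcal S_b$ is typical. We may also assume that $X_b$ has no root of type $(1,1)$. Then $\alpha$ is nef and $H_s$ is continuous on $[0,\infty)$. So Theorem \ref{suf}(b) applies with $A=A_0$, and Theorem \ref{main}(b) holds with $\gamma=c/A_0$.

\end{document}
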